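\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\SL}{\mathrm{SL}_1(D)}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\sma}{\wedge}
\newcommand{\arr}{\longrightarrow}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
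\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\title[Lubin--Tate theory and algebraic $K$-theory]{Higher Lubin--Tate theories are not the algebraic $K$-theory of commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suslin proved that $p$-adic complex $K$-theory is the $K(1)$-localized algebraic $K$-theory of the complex numbers, and Ausoni and Rognes conjectured an analogue for Lubin--Tate theory of every height.  A commutative ring spectrum $R$ realizing this analogue at height two would describe elliptic cohomology in terms of bundles of $R$-modules.  We prove that there is no such $R$.  At every prime and every height $h \geq 2$, the $K(h)$-localized algebraic $K$-theory of a commutative ring spectrum is either zero or not complex orientable.  We also determine which Galois extensions of the $K(h)$-local sphere can map to it: after an unramified extension of scalars, they are exactly the abelian ones.  Both results follow from the construction of a multiplicative characteristic class for $R$-bundles whose values are fixed by the norm one subgroup of the Morava stabilizer group.
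\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Complex $K$-theory owes much of its usefulness to two features: its classes are represented by bundles, which can be added and multiplied, and it has Chern classes.  The algebraic $K$-theory of ring spectra is a natural place to look for cohomology theories of greater chromatic height with the same features.  Lind \cite{Lind} proved that if $R$ is a connective ring spectrum and $X$ is a finite complex, then $K(R)^0(X)$ is a Grothendieck group of bundles of $R$-module spectra defined over acyclic covers of $X$.  If $R$ is commutative, then $K(R)$ is multiplicative and its height exceeds that of $R$ by one \cite{BSY}.  One would therefore like to find a commutative $R$ for which $K(R)$ becomes, after chromatic localization, elliptic cohomology or one of the Lubin--Tate theories $E_h$ with $h \geq 2$.  Our main result says that this cannot be done.

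\begin{theorem}\label{thm:main}
Let $p$ be a prime, let $h \geq 2$, and let $R$ be a commutative ring spectrum with $L_{K(h)}K(R) \neq 0$.  Then the class $\alpha_1 \in \pi_{2p-3}\bS$ has nonzero image in $\pi_* L_{K(h)}K(R)$.  If $p$ is odd, the whole $p$-primary image of $J$ maps injectively.

In particular, $L_{K(h)}K(R)$ is not complex orientable, and it is not equivalent to a Lubin--Tate theory even as a spectrum.
\end{theorem}

\noindent Here commutative means $E_\infty$, and $\alpha_1 = \eta$ when $p = 2$.  The hypothesis holds exactly when $L_{K(h-1)}R \neq 0$, and no connectivity or finiteness is assumed.  Thus the theorem applies to the iterated algebraic $K$-theory spectra of $ku$ studied in \cite{LSW}, and it continues to apply however the commutative ring spectrum is enlarged at each stage, as long as its height does not drop.

The question goes back to Suslin's equivalence $L_{K(1)}K(\bC) \simeq KU_p$ \cite{Sus}, which shows that the theorem is false for $h = 1$.  Baas, Dundas and Rognes proposed $K(ku)$, the cohomology theory of $2$-vector bundles, as a form of elliptic cohomology \cite{BDR, BDRR}.  The calculations of Ausoni and Rognes \cite{AR02, Aus} show that $K(ku)$ has height two, but that it behaves more like the $K$-theory of a local field than like that of $\bC$.  Ausoni and Rognes conjectured that the discrepancy disappears over a separable closure $\Omega_n$ of a fraction field of $E_n$, so that
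\[
L_{K(n+1)}K(\Omega_n) \simeq E_{n+1};
\]
see \cite{AR08} and \cite[\S10]{AR09}.  Their fraction field is a hypothetical object, which they did not require to be a ring spectrum.  Theorem \ref{thm:main} shows that for $n \geq 1$ no commutative ring spectrum can serve as $\Omega_n$, and neither can a spectral scheme or stack with a point of height $n$.  It does not exclude objects of a more general kind, such as $E_m$-ring spectra with $m$ finite.  Some restriction is necessary, since every spectrum is the nonconnective $K$-theory of a stable $\infty$-category \cite{RSW}.

For particular rings, classes from the sphere have been detected in algebraic $K$-theory by explicit calculation, for instance for the Adams summand \cite{AR02}, for $K(\bF_q)$ \cite{AK}, and for $BP\langle 2 \rangle$ \cite{AACHR}.  A calculation for one ring does not tell us whether the classes survive in its extensions.  Indeed, $\alpha_1$ is nonzero in $L_{K(1)}K(\bQ_p)$ and dies over $\overline{\bQ}_p$.  Our proof uses no calculation of $K$-groups.  It also produces $v_h$-periodic families that survive for every $R$ (Proposition \ref{prop:families}).

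Lubin--Tate theory is a Galois extension of the $K(h)$-local sphere, and part of this extension is known to come from algebraic $K$-theory.  Ben-Moshe, Carmeli, Schlank and Yanovski proved that $K$-theory carries the cyclotomic extensions of height $h - 1$ to those of height $h$ \cite{BCSY}.  We show that nothing beyond the abelian extensions can be reached.  Let $D$ be the central division algebra of invariant $1/h$ over $\bQ_p$, let $q = p^h$, and let
\[
\SL \subset \cO_D^\times \subset \bG_h = \cO_D^\times \rtimes \Gal(\bF_q/\bF_p)
\]
be the subgroup of elements of reduced norm one in the Morava stabilizer group.  It is the closure of the commutator subgroup of $\bG_h$.  We write $\bS_{W(k)}$ for the spherical Witt vectors of a perfect field $k$.

\begin{theorem}\label{thm:galois}
Let $h \geq 2$.  The following conditions on a closed subgroup $H \subset \bG_h$ are equivalent.
\begin{itemize}
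\item[(i)] For some commutative ring spectrum $R$ with $L_{K(h)}K(R) \neq 0$, there is a multiplicative map $E_h^{hH} \arr L_{K(h)}(\bS_{W(\bF_q)} \sma K(R))$.
\item[(ii)] $H$ contains $\SL$, that is, $E_h^{hH}$ is an abelian extension of $L_{K(h)}\bS$.
\end{itemize}
\end{theorem}

\noindent The same argument shows that $\tmf$ admits no multiplicative map to a nonzero $L_{K(2)}K(R)$ at any prime (Corollary \ref{cor:tmf}).

Both theorems are consequences of a general invariance theorem.  Write $E_h(k)$ for the Lubin--Tate theory of height $h$ over an algebraically closed field $k$.

\begin{theorem}\label{thm:invariance}
Let $h \geq 2$ and let $R$ be a commutative ring spectrum with $L_{K(h)}K(R) \neq 0$.  Then there are an algebraically closed field $k$ of characteristic $p$ and a multiplicative map
\[
\theta \colon L_{K(h)}K(R) \arr E_h(k)
\]
such that $g \circ \theta \simeq \theta$ for every $g \in \SL$.
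\end{theorem}

In the language of \cite{Lind}, $\theta$ assigns to each lifted $R$-bundle over $X$ a characteristic class in $E_h(k)^0(X)^{\SL}$.  The existence of some multiplicative map to a Lubin--Tate theory is due to Yuan \cite{Yuan} and Burklund, Schlank and Yuan \cite{BSY}.  What is new is the invariance.

In order to prove Theorem \ref{thm:invariance}, we use the chromatic Nullstellensatz \cite{BSY} to reduce to the case $R = E_{h-1}(k)$.  Let $C$ be a completed algebraic closure of $k((s))$.  We construct a Lubin--Tate spectrum $\Omega$ of height $h-1$ and a map $K(\Omega) \arr E_h(C)$ that is equivariant for a large group $\Gamma$ of automorphisms of $C$.  The group $\Gamma$ surjects onto the stabilizer group of height $h$ and also maps to the one of height $h-1$.  Since
\[
\gcd(p^h - 1, p^{h-1} - 1) = p - 1,
\]
the second map is unable to detect $\SL$.  A rigidity property of $C$ then lets us replace $C$ by $k$.

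The construction of the equivariant map is a variant of Yuan's use of the $C_p$-Tate construction \cite{Yuan}.  It is modeled on untilting in $p$-adic Hodge theory, and on the descriptions of $\THH(\bF_p)$ and $\THH(\bZ)$ as Tate constructions by Nikolaus--Scholze \cite{NS} and Devalapurkar--Raksit \cite{DR}.  Lubin--Tate theories of adjacent heights are also compared in recent work on chromatic splitting \cite{BMR}.

\subsection*{Outline}  In \S\ref{sec:LT} we state the results that we quote about Lubin--Tate spectra and localized $K$-theory, and draw two consequences.  The algebraic facts about the stabilizer group and the field $C$ are proved in \S\ref{sec:group}.  We construct $\Omega$ in \S\ref{sec:untilt} and prove Theorem \ref{thm:invariance} in \S\ref{sec:class}.  Theorems \ref{thm:main} and \ref{thm:galois} are deduced in \S\ref{sec:applications}.

\subsection*{Conventions}  We work in the $\infty$-category of spectra.  A map of commutative ring spectra is an $E_\infty$-map, while a multiplicative map is only required to preserve the unit and the product up to homotopy.  We fix a prime $p$ and a height $h \geq 2$, and set
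\[
n = h - 1, \qquad q = p^h, \qquad \cK(R) = L_{K(h)}K(R).
\]
The versions of $K(R)$ built from free or from perfect modules over a connective ring, and the connective and nonconnective versions, differ by bounded above spectra and so give the same $\cK(R)$.  The circle group is denoted by $\bT$.


\section{Lubin--Tate spectra and localized $K$-theory}\label{sec:LT}

In this section we fix notation and collect the results from the literature on which the proof depends.

Let $m \geq 1$.  If $B$ is a complex orientable commutative ring spectrum, then its $K(m)$-localization agrees with its $T(m)$-localization, and is obtained by inverting $v_m$ and completing at $I_m = (p, v_1, \dotsc, v_{m-1})$ \cite{Hov, HS}.  If $\pi_*B$ is even and this sequence is regular on $v_m^{-1}\pi_*B$, then $\pi_* L_{K(m)}B$ is even, the sequence remains regular, and the quotient is $v_m^{-1}\pi_*B/I_m$.

\begin{definition}
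A Lubin--Tate spectrum of height $m$ is a $K(m)$-local commutative ring spectrum $B$ such that $\pi_*B$ is even and has a unit of degree two, the sequence $p, v_1, \dotsc, v_{m-1}$ is regular, and the degree zero part $\kappa(B)$ of $\pi_*B/I_m$ is a perfect ring.  We call $\kappa(B)$ the residue ring of $B$.  It carries a formal group of exact height $m$.
\end{definition}

\begin{theorem}[Goerss--Hopkins--Miller, Lurie {\cite[\S5]{Lur}}]\label{thm:GHM}
Every formal group law of exact height $m$ over a perfect $\bF_p$-algebra $S$ is realized by a Lubin--Tate spectrum with homotopy ring $W(S)[[u_1, \dotsc, u_{m-1}]][u^{\pm 1}]$.  If $B$ and $B'$ are Lubin--Tate spectra of height $m$, then the space of maps of commutative ring spectra $B \arr B'$ is discrete.  Its points are the pairs consisting of a homomorphism $\kappa(B) \arr \kappa(B')$ and an isomorphism between the two resulting formal groups over $\kappa(B')$.
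\end{theorem}

\noindent The universal property in \cite[5.0.2]{Lur} is stated for the spectra constructed there.  Any $B$ satisfying our definition is one of these, because the comparison map is an equivalence modulo $I_m$.

Let $\bH$ be the Honda formal group law of height $h$ over $\bF_p$, with $p$-series $s^q$.  For a perfect ring $S$, let $E(S)$ be the Lubin--Tate spectrum of $\bH$ over $S$.  Thus $E_h = E(\bF_q)$.  From now on $k$ is an algebraically closed field of characteristic $p$, and we write
\[
E = E(k), \qquad A = \pi_0 E = W(k)[[u_1, \dotsc, u_n]], \qquad \fm = (p, u_1, \dotsc, u_n).
\]
We choose the parameters $u_i$, the unit $u \in \pi_2 E$ and a coordinate $t \in E^0(B\bT)$ in the usual way, so that the formal group law of $E$ reduces to $\bH$ and
\begin{equation}\label{eq:pseries}
[p](t) = pt +_E u_1 t^p +_E \dotsb +_E u_n t^{p^n} +_E t^{q}.
\end{equation}
Then $v_i = u_i u^{p^i - 1}$ for $1 \leq i \leq n$, and $v_h = u^{q-1}$.  The group $G = \Aut(\bH_k) = \cO_D^\times$ acts on $E$.

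Similarly, $E'$ denotes the Lubin--Tate spectrum of the Honda formal group law of height $n$ over $k$, and $G' = \cO_{D'}^\times$ denotes the automorphism group of that formal group law.  The group $G'$ is an extension of a cyclic group of order $p^n - 1$ by a pro-$p$ group, and it does not change when $k$ is enlarged.

\begin{theorem}\label{thm:inputs} \hspace{2in}
\begin{itemize}
\item[(i)] \textup{(Purity \cite{LMMT, CMNN})}  The functor $\cK$ inverts every map of ring spectra that is both a $T(n)$-equivalence and a $T(h)$-equivalence.
\item[(ii)] \textup{(Hahn \cite{Hahn})}  A $K(n)$-acyclic commutative ring spectrum is $K(h)$-acyclic.
\item[(iii)] \textup{(Chromatic Nullstellensatz \cite{BSY})}  A commutative ring spectrum that is not $T(n)$-acyclic admits a map of commutative ring spectra to $E'$, for some choice of the algebraically closed field $k$.
\end{itemize}
\end{theorem}

A ring spectrum is $K(m)$-acyclic if and only if it is $T(m)$-acyclic, by the nilpotence theorem.  Hence (i) and (ii) show that a commutative ring spectrum $R$ with $\cK(R) \neq 0$ satisfies the hypothesis of (iii).  We will also use purity in the following form:
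\begin{equation}\label{eq:purity}
\cK(B) \overset{\simeq}{\arr} \cK(L_{K(n)}B)
\end{equation}
whenever $B$ is either $L_n$-local, or complex orientable and $K(h)$-acyclic.  In both cases $B \arr L_{K(n)}B$ is a $T(n)$-equivalence between $T(h)$-acyclic spectra.

We call a finite $p$-local spectrum \emph{small} if it has type at least $h$.  If $V$ is small, then the functor $[V, L_{K(h)}(-)]$ preserves filtered colimits \cite{HS}.

\begin{lemma}\label{lem:phantom}
Let $S$ be a perfect field and let $Y$ be a spectrum.  Two maps $Y \arr E(S)$ are homotopic if they become homotopic after composition with every map from a small spectrum to $Y$.
\end{lemma}
\begin{proof}
We may assume that $Y$ is $p$-local.  The fiber of $Y \arr L_n^f Y$ is a filtered colimit of small spectra $V_\alpha$, and it maps to $Y$ by a $K(h)$-equivalence.  Each $E(S)^i(V_\alpha)$ has finite length over $\pi_0 E(S)$.  The higher derived limits of a cofiltered system of modules of finite length vanish \cite[\S7]{Jen}.  Therefore $E(S)^0(Y) \cong \lim_\alpha E(S)^0(V_\alpha)$.
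\end{proof}

\begin{lemma}\label{lem:smooth}
If $V$ is small, then every element of $[V, \cK(E')]$ is fixed by an open normal subgroup of $G'$.
\end{lemma}
\begin{proof}
Let $E_n$ be the Lubin--Tate spectrum of the Honda formal group law of height $n$ over $\bF_{p^n}$.  For each open normal subgroup $N \subset G'$, Devinatz and Hopkins construct a $K(n)$-local commutative ring spectrum $E_n^{hN}$ with an $N$-invariant map to $E_n$, and the map $\colim_N E_n^{hN} \arr E_n$ is a $K(n)$-equivalence \cite{DH}.  The canonical map $\bS_{W(k)} \arr E'$ is $G'$-invariant, by the universal property of spherical Witt vectors \cite[5.2.7]{Lur}.  We obtain $N$-invariant maps of commutative ring spectra
\[
B_N = \bS_{W(k)} \sma E_n^{hN} \arr E'.
\]
The $K(n)$-localization of $\colim_N B_N$ is a Lubin--Tate spectrum with residue ring $k \otimes_{\bF_p} \bF_{p^n} \cong k^n$, and its map to $E'$ is the projection onto a factor.  The rings $B_N$ and their colimit are $L_n$-local, and $K$-theory preserves filtered colimits and finite products.  By \eqref{eq:purity}, the map
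\[
\colim_N [V, \cK(B_N)] \arr [V, \cK(E')]
\]
is surjective.  An element coming from $B_N$ is fixed by $N$.
\end{proof}


\section{The stabilizer group and its action on a valued field}\label{sec:group}

This section is purely algebraic.  We first show that the stabilizer groups of heights $h$ and $h-1$ have very little in common.  We then introduce the field $C$ and prove the rigidity property mentioned in the introduction.

Recall that $\cO_D$ is generated over $W(\bF_q)$ by an element $\Pi$ with $\Pi^h = p$ and $\Pi a = a^p \Pi$ for Teichm\"uller representatives $a$.  The endomorphism of $\bH$ corresponding to $a\Pi^j$ is $s \mapsto a s^{p^j}$.  Let $\zeta$ generate $\bF_q^\times \subset G$, and put $\omega = \zeta^{p-1}$.  Then $\omega$ has order $1 + p + \dotsb + p^{h-1}$, and it generates the group of elements of norm one in $\bF_q^\times$.  The next lemma is a standard kind of commutator calculation.

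\begin{lemma}\label{lem:normal}
The smallest closed normal subgroup of $G$ containing $\omega$ is $\SL$.
\end{lemma}
\begin{proof}
Call this subgroup $Q$.  It is contained in $\SL$.  For $i \geq 1$, let $U_i = 1 + \Pi^i \cO_D$ and identify $U_i/U_{i+1}$ with $\bF_q$ by $1 + a\Pi^i \mapsto a$.  The groups $Q$ and $\SL$ have the same image in $G/U_1 = \bF_q^\times$.  Since $Q$ is closed, it suffices to show that $Q \cap U_i$ and $\SL \cap U_i$ have the same image in $U_i/U_{i+1}$ for every $i$.

Suppose that $h$ does not divide $i$.  The order of $\omega$ is too large for it to lie in a proper subfield of $\bF_q$, so $\omega^{1 - p^i} \neq 1$.  The commutator of $\omega$ with $1 + a\Pi^i$ lies in $Q$ and has class $(\omega^{1-p^i} - 1)a$.  Hence $Q \cap U_i$ surjects onto $U_i/U_{i+1}$.

Suppose that $i = hj$.  An element of $U_i$ with class $a$ has reduced norm congruent to $1 + p^j \Tr_{\bF_q/\bF_p}(a)$ modulo $p^{j+1}$.  Thus the class of an element of $\SL \cap U_i$ has trace zero, and so has the form $b^p - b$.  By the previous paragraph, $Q \cap U_1$ contains an element with class $1$.  Its commutator with $1 + b\Pi^{i-1}$ lies in $Q \cap U_i$ and has class $b^p - b$.
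\end{proof}

\begin{proposition}\label{prop:coprime}
Let $\Gamma \arr G$ be a surjective homomorphism of abstract groups, and let $\rho \colon \Gamma \arr G'$ be any homomorphism.  For every open normal subgroup $N \subset G'$, the closure of the image of $\rho^{-1}(N)$ in $G$ contains $\SL$.
\end{proposition}
\begin{proof}
The image $G_N$ of $\rho^{-1}(N)$ is normal in $G$, and $G/G_N$ is a quotient of a subgroup of $G'/N$.  Its order therefore divides $(p^n - 1)p^r$ for some $r$.  The order of the image of $\zeta$ in $G/G_N$ divides both this number and $p^{n+1} - 1$, so it divides $p - 1$.  Hence $\omega \in G_N$, and Lemma \ref{lem:normal} applies.
\end{proof}

The action of $G$ on $E$ induces an action on $E^0(B\bT)/\fm = k[[s]]$, where $s$ is the reduction of $t$.  This action is $k$-linear, and is given by substituting the automorphisms of $\bH$ for $s$.

\begin{definition}\label{def:Gamma}
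Let $C$ be the completion of an algebraic closure of $k((s))$, and let $\cO$ be its valuation ring.  Let $\Gamma$ be the group of pairs $(g, \sigma)$, where $g \in G$ and $\sigma$ is an isometric automorphism of $C$ extending the action of $g$ on $k((s))$.  We regard $\Gamma$ as a discrete group.
\end{definition}

The field $C$ is algebraically closed.  The projection $\Gamma \arr G$ is surjective, and its kernel is the absolute Galois group of $k((s))$.

\begin{proposition}\label{prop:rigid}
An element of $C$ with finite $\Gamma$-orbit lies in $k$.
\end{proposition}
\begin{proof}
Such an element is algebraic over the fixed field $C^\Gamma$, so it suffices to show that $C^\Gamma = k$.  By Ax's theorem \cite{Ax}, the fixed field of the absolute Galois group is the completed perfection of $k((s))$.  An element of this field is a series
\[
f = \sum_{i \in \bZ[1/p]} a_i s^i, \qquad a_i \in k,
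\]
with only finitely many nonzero terms below any given exponent.  Suppose that $f$ is fixed by $G$ and is not constant.

For each integer $\nu$ that occurs as the $p$-adic valuation of a nonzero exponent of $f$, let $i_\nu$ be the least such exponent.  The numbers $i_\nu$ are distinct, so only finitely many of them lie below any bound.  For $j \geq 1$, put
\[
w_j(\nu) = i_\nu + (p^j - 1)p^\nu.
\]
The function $w_j$ attains its minimum $W_j$ on a finite nonempty set $M_j$.  Let $\nu_j$ be the least element of $M_j$.

For $c \in \bF_q$, some element $g$ of $G$ acts by
\[
s \longmapsto s +_{\bH} c s^{p^j} = s + c s^{p^j} + \text{higher terms}.
\]
If the exponent $i$ has $p$-adic valuation $\nu$, then
\[
g(s^i) - s^i = (i/p^\nu)\, c^{p^\nu} s^{i + (p^j - 1)p^\nu} + \text{higher terms}.
\]
The coefficient of $s^{W_j}$ in $g(f) - f = 0$ gives the equation
\[
\sum_{\nu \in M_j} (i_\nu/p^\nu)\, a_{i_\nu} c^{p^\nu} = 0 \qquad \text{for all $c \in \bF_q$,}
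\]
in which every coefficient is nonzero.  Distinct automorphisms of $\bF_q$ are linearly independent over $k$, so two elements of $M_j$ are congruent modulo $h$.  In particular, $\nu_j \leq \max M_j - h$.

If $\nu \in M_j$ and $\nu' \in M_{j+1}$, then adding the inequalities $w_j(\nu) \leq w_j(\nu')$ and $w_{j+1}(\nu') \leq w_{j+1}(\nu)$ shows that $\nu' \leq \nu$.  Therefore $\nu_{j+1} \leq \nu_j - h$ for every $j$.  It follows that
\[
W_{j+1} \leq w_{j+1}(\nu_j) = W_j + (p^{j+1} - p^j)p^{\nu_j} \leq W_j + p^{\,j + 1 + \nu_1 - h(j-1)}.
\]
Since $h \geq 2$, the last terms are summable, and the sequence $W_j$ is bounded above.  But $i_{\nu_j} \leq W_j$, and the exponents $i_{\nu_j}$ are all distinct.  This is a contradiction.
\end{proof}


\section{The untilt of a Lubin--Tate spectrum}\label{sec:untilt}

We now build a commutative ring spectrum $Z$ with commuting actions of a circle and of $\Gamma$.  Its $K(n)$-localization will be a Lubin--Tate spectrum of height $n$, while the $K(h)$-localization of its homotopy fixed points for the circle will be $E(C)$.

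By Theorem \ref{thm:GHM}, the group $\Gamma$ acts on $F = E(\cO)$ and on $E(C)$.  An element $(g, \sigma)$ acts by $\sigma$ on the residue ring and by $g$ on the formal group.  The maps $E \arr F \arr E(C)$ are equivariant.  The mapping spaces between Lubin--Tate spectra are discrete, so these actions and maps are automatically homotopy coherent.

\begin{construction}\label{con:point}
The function spectrum $E^{B\bT}$ is a commutative ring spectrum with $G$-action and with $\pi_0 E^{B\bT} = A[[t]]$.  The $p$-th power map of $\bT$ induces a $G$-equivariant endomorphism $\varphi$ of it.  Modulo $\fm$, this is the $k$-linear endomorphism $s \mapsto s^q$ of $k[[s]]$.  Hence
\[
F_\infty = L_{K(h)} \colim \bigl( E^{B\bT} \overset{\varphi}{\arr} E^{B\bT} \overset{\varphi}{\arr} \dotsb \bigr)
\]
is a Lubin--Tate spectrum with $G$-action whose residue ring is the perfection of $k[[s]]$, and whose formal group is pulled back from $E$.  The inclusion of this residue ring in $\cO$ is $\Gamma$-equivariant.  By Theorem \ref{thm:GHM}, we obtain $\Gamma$-equivariant maps of commutative ring spectra
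\[
E^{B\bT} \arr F_\infty \arr F.
\]
\end{construction}

We continue to write $t$ for the image of $t$ in $\pi_0 F = W(\cO)[[u_1, \dotsc, u_n]]$.  It reduces to $s \in \cO$ modulo $\fm$.  Since $\cO$ is $s$-adically complete and $s$-torsion-free, the ring $\pi_0 F$ is $(\fm, t)$-adically complete and the sequence $p, u_1, \dotsc, u_n, t$ is regular on it.  By the local criterion for flatness, $\pi_0 F$ is flat over the regular local ring $A[[t]]$.

Let $e = \tau_{\geq 0}E$, with the trivial action of $\bT$.  The class $x = t/u$ is a complex orientation of $e$.  The group $\pi_{2j} e^{B\bT}$ is $u^j A[[t]]$ for $j \geq 0$ and $x^{-j}A[[t]]$ for $j \leq 0$.  Put
\[
\xi = [p](t)/t \in A[[t]],
\]
so that the $p$-series of $x$ is $\xi x$.  The usual calculation of the Tate construction for a complex oriented ring spectrum gives
\begin{equation}\label{eq:tate}
\pi_* e^{tC_p} = (A[[t]]/\xi)[x^{\pm 1}], \qquad u = t x^{-1}.
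\end{equation}
The spectrum $e^{tC_p}$ has a residual action of the circle $\bT' = \bT/C_p$.

\begin{construction}\label{con:Z}
Let $\Lambda = \tau_{\geq 0}(e^{B\bT}) \simeq \tau_{\geq 0}(E^{B\bT})$, so that $\pi_*\Lambda = A[[t]][u]$.  Construction \ref{con:point} gives a map $\Lambda \arr \tau_{\geq 0}F$.  We also have the composite
\[
\Lambda \arr e^{B\bT} = (e^{hC_p})^{h\bT'} \arr e^{hC_p} \arr e^{tC_p}.
\]
Both maps are $(\bT' \times \Gamma)$-equivariant, where $\bT'$ acts trivially on $\Lambda$ and on $\tau_{\geq 0}F$.  Define
\[
Z = e^{tC_p} \sma_{\Lambda} \tau_{\geq 0}F, \qquad \Omega = L_{K(n)}Z.
\]
Then $Z$ is a commutative ring spectrum with an action of $\bT' \times \Gamma$.  By \eqref{eq:tate} and flatness,
\begin{equation}\label{eq:Z}
\pi_* Z = (\pi_0 F/\xi)[x^{\pm 1}].
\end{equation}
\end{construction}

\begin{proposition}\label{prop:height_h}
There is a $\Gamma$-equivariant equivalence of commutative ring spectra $L_{K(h)}(Z^{h\bT'}) \simeq E(C)$.  The spectrum $Z$ is $K(h)$-acyclic.
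\end{proposition}
\begin{proof}
The ring spectrum $Z^{h\bT'}$ receives maps from $\tau_{\geq 0}F$ and from $e^{B\bT}$ that agree on $\Lambda$.  The map $e^{B\bT'} \arr e^{B\bT}$ carries the Euler class of the standard representation of $\bT'$ to $y = \xi x$.  Since $Z$ is even, its homotopy fixed point spectral sequence $(\pi_*Z)[[y]]$ collapses.  Thus $\pi_* Z^{h\bT'}$ is even, $y$-torsion-free and $y$-adically complete in each degree, and its quotient by $y$ is $\pi_*Z$.

The class $x$ is a unit modulo $y$, and is therefore a unit.  We obtain a homomorphism
\[
(\pi_0 F)[x^{\pm 1}] \arr \pi_* Z^{h\bT'}.
\]
In each degree, both sides are $\xi$-adically complete and $\xi$-torsion-free.  The map is an isomorphism modulo $\xi$ by \eqref{eq:Z}, so it is an isomorphism.

Inverting $v_h = (t/x)^{q-1}$ amounts to inverting $t$, after which $I_h$ is generated by $\fm$.  Hence $L_{K(h)}(Z^{h\bT'})$ is a Lubin--Tate spectrum with residue ring $\cO[1/s] = C$.  It receives a $\Gamma$-equivariant map from $L_{K(h)}\tau_{\geq 0}F = F$ that induces the inclusion $\cO \subset C$.  Theorem \ref{thm:GHM} now identifies it equivariantly with $E(C)$.

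Finally, $Z$ is the cofiber of multiplication by $\xi$ on $Z^{h\bT'}$.  Since $\xi \equiv s^{q-1}$ modulo $\fm$, the element $\xi$ is a unit in $\pi_0 E(C)$.  Thus $L_{K(h)}Z = 0$.
\end{proof}

\begin{proposition}\label{prop:height_n}
The spectrum $\Omega$ is a Lubin--Tate spectrum of height $n$.  Its residue ring is an algebraically closed field containing $k$, and $\Gamma$ acts trivially on $k$.
\end{proposition}
\begin{proof}
Since $n \geq 1$, inverting $v_n = u_n (t/x)^{p^n - 1}$ in \eqref{eq:Z} amounts to inverting both $u_n$ and $t$.  The ideal $I_n$ is then generated by $p, u_1, \dotsc, u_{n-1}$.  Modulo these elements, \eqref{eq:pseries} gives
\[
\xi = t^{p^n - 1}\xi', \qquad \xi' = a u_n + t^{q - p^n},
\]
where $a$ is a unit of $k[[u_n, t]]$.  In particular $p, u_1, \dotsc, u_{n-1}, \xi$ is a regular sequence in the noetherian local ring $A[[t]]$, and it remains regular when $\xi$ is placed first.  By flatness, $p, u_1, \dotsc, u_{n-1}$ is regular on $\pi_0 F/\xi$.  It remains to identify
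\[
\kappa(\Omega) = (\cO[[u_n]]/\xi')[(u_n t)^{-1}].
\]

Here $t$ is a power series in $u_n$ with constant term $s$.  The exponent $q - p^n$ is divisible by $p$, so $t^{q-p^n}$ has no linear term.  We may therefore write $\xi' = s^{q - p^n} + u_n w$, where $w$ is a unit of $\cO[[u_n]]$.  Using $u_n w$ as the power series variable, we see that $\cO[[u_n]]/\xi' \cong \cO$, and that $u_n$ corresponds to a unit multiple of $s^{q-p^n}$.  Inverting $u_n$ gives $C$, and it also inverts $t$ because $t^{q-p^n} = -a u_n$.  Thus $\kappa(\Omega)$ is isomorphic to $C$ as a field.

The subfield $k$ is the image of $W(k) \subset \pi_0 E$, on which $\Gamma$ acts trivially.
\end{proof}

\begin{corollary}\label{cor:ch}
There is a $\Gamma$-equivariant map of commutative ring spectra
\[
\ch \colon \cK(\Omega) \arr E(C).
\]
\end{corollary}
\begin{proof}
Identify $\bT'$ with the circle that acts on $\THH$.  The functor $\THH$ is left adjoint to the forgetful functor from commutative ring spectra with circle action \cite[IV.2.2]{NS}.  The counit is a map $\THH(Z) \arr Z$ that is equivariant for the circle and, by naturality, for $\Gamma$.  Composing with the multiplicative trace \cite{BGT}, we obtain $\Gamma$-equivariant maps of commutative ring spectra
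\[
K(Z) \arr \THH(Z)^{h\bT'} \arr Z^{h\bT'}.
\]
Now apply $L_{K(h)}$.  The target becomes $E(C)$ by Proposition \ref{prop:height_h}.  Since $Z$ is complex orientable and $K(h)$-acyclic, the source becomes $\cK(\Omega)$ by \eqref{eq:purity}.
\end{proof}


\section{The invariant characteristic class}\label{sec:class}

In this section we restrict the map $\ch$ to the $K$-theory of $E'$ and use the results of \S\ref{sec:group} to prove Theorem \ref{thm:invariance}.

Any two formal groups of height $n$ over the algebraically closed field $\kappa(\Omega)$ are isomorphic.  By Theorem \ref{thm:GHM}, the maps of commutative ring spectra $E' \arr \Omega$ that induce the inclusion $k \subset \kappa(\Omega)$ form a nonempty set on which $G'$ acts freely and transitively.  Choose one such map $\iota$.  Since $\Gamma$ fixes $k$, there is a unique homomorphism $\rho \colon \Gamma \arr G'$ such that
\begin{equation}\label{eq:rho}
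\gamma \circ \iota \simeq \iota \circ \rho(\gamma) \qquad \text{for all $\gamma \in \Gamma$.}
\end{equation}
Let
\[
c = \ch \circ \cK(\iota) \colon \cK(E') \arr E(C),
\]
and let $j \colon E \arr E(C)$ be the map induced by $k \subset C$.

\begin{proposition}\label{prop:constant}
Let $V$ be small and let $a \colon V \arr \cK(E')$ be any map.  Then $c \circ a \simeq j \circ b$ for a class $b \in E^0(V)$ that is fixed by $\SL$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:smooth}, the class $a$ is fixed by an open normal subgroup $N \subset G'$.  By \eqref{eq:rho} and the equivariance of $\ch$, the class $c \circ a \in E(C)^0(V)$ is fixed by the subgroup $\rho^{-1}(N)$, which has finite index in $\Gamma$.

Put $M = E^0(V) = W(k) \otimes_{W(\bF_q)} E_h^0(V)$.  The group $E_h^0(V)$ is finite and $G$ acts on it continuously.  Hence $M$ is a finite direct sum of modules $W_r(k)$, and an open subgroup of $G$ acts trivially on $M$.  There is an isomorphism
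\[
E(C)^0(V) \cong W(C) \otimes_{W(k)} M,
\]
under which $(g, \sigma) \in \Gamma$ acts as $W(\sigma) \otimes g$ and $j$ induces the inclusion of $M$.

A subgroup of finite index in $\Gamma$ fixes $c \circ a$ and acts trivially on $M$.  If we write $c \circ a$ as a tuple of elements of the rings $W_r(C)$, then all of their Witt components are fixed by this subgroup.  By Proposition \ref{prop:rigid}, these components lie in $k$.  Thus $c \circ a \simeq j \circ b$ for a unique $b \in M$.

The stabilizer of $b$ in $G$ is open, hence closed, and it contains the image of $\rho^{-1}(N)$.  By Proposition \ref{prop:coprime}, it contains $\SL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariance}]
By Theorem \ref{thm:inputs}, there is a map of commutative ring spectra $R \arr E'$ for some algebraically closed field $k$.  It therefore suffices to treat the case $R = E'$.

Choose a basis of $C$ over $k$ that contains $1$, and lift it to $\pi_0 E(C)$, lifting $1$ to $1$.  The resulting map from a wedge of copies of $E$ to $E(C)$ is an equivalence modulo $\fm$, and so is a $K(h)$-equivalence.  Projection to the summand indexed by $1$ gives a map $r \colon E(C) \arr E$ with $r \circ j \simeq \mathrm{id}$.  Define
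\[
\theta = r \circ c \colon \cK(E') \arr E.
\]

Let $V$ be small and let $a \colon V \arr \cK(E')$ be a map.  In the notation of Proposition \ref{prop:constant}, we have $\theta \circ a \simeq b$.  Hence $j \circ \theta \circ a \simeq c \circ a$, and $g \circ \theta \circ a \simeq \theta \circ a$ for all $g \in \SL$.  Lemma \ref{lem:phantom}, applied to the fields $C$ and $k$, shows that
\[
j \circ \theta \simeq c \qquad \text{and} \qquad g \circ \theta \simeq \theta.
\]
The maps $c$ and $j$ are multiplicative and $j$ has a left inverse, so $\theta$ is multiplicative.
\end{proof}


\section{Orientations, Galois extensions and periodic families}\label{sec:applications}

We now deduce Theorems \ref{thm:main} and \ref{thm:galois}.  Throughout the section, $R$ is a commutative ring spectrum with $\cK(R) \neq 0$, and $\theta \colon \cK(R) \arr E$ is a map as in Theorem \ref{thm:invariance}.

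The failure of complex orientability can be seen at once.  The map $\theta$ would carry a complex orientation of $\cK(R)$ to a complex orientation of $E$ fixed by $\SL$.  The elements of $1 + \Pi\cO_D$ fix $u$ modulo $\fm$, so those lying in $\SL$ would fix a coordinate on $\bH$.  But only the identity automorphism of a formal group fixes a coordinate.  To detect the image of $J$, we need the following well known consequence of the existence of the period map.

\begin{lemma}\label{lem:weights}
If $m \neq 0$, then $\pi_{2m}E$ has no nonzero element fixed by $\SL$.
\end{lemma}
\begin{proof}
Let $L = W(k)[1/p]$, and let $\mathcal{X}$ be the rigid analytic open ball over $L$ associated to $A$.  Let $P$ be the $h$-dimensional representation of $D$ over $L$.  Gross and Hopkins \cite{GH} construct an equivariant \'etale map from $\mathcal{X}$ to the projective space of $P$, under which $\cO(1)$ pulls back to the Lie algebra of the universal deformation.  It lifts to an $\SL$-equivariant \'etale map $\Phi \colon \widetilde{\mathcal{X}} \arr P \setminus \{0\}$, where $\widetilde{\mathcal{X}}$ is the complement of the zero section in the line bundle of invariant differentials.  An element $z \in \pi_{2m}E$ defines an analytic function on $\widetilde{\mathcal{X}}$ that is homogeneous of degree $-m$ on each fiber.

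Suppose that $z$ is invariant.  Near an $L$-point of $\widetilde{\mathcal{X}}$ with image $v \in P$, we may use $\Phi$ to regard $z$ as an analytic function on a neighborhood of $v$.  It satisfies $z(gv) = z(v)$ for all $g \in \SL$ sufficiently close to $1$.  Hence its differential at $v$ annihilates $Xv$ for every $X$ in the Lie algebra of $\SL$.  The $L$-span of this Lie algebra is $\mathfrak{sl}(P)$, and $\mathfrak{sl}(P)v = P$ because $h \geq 2$.  So the differential of $z$ vanishes at every $L$-point.  By homogeneity, $mz$ vanishes at every $L$-point, and therefore $z = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $i \geq 1$ if $p$ is odd, and let $i = 1$ if $p = 2$.  Put $m = i(p-1)$.  There is a class $a_i \in \pi_{2m}(\bS/p)$ whose $BP$-Hurewicz image is $v_1^i$ and whose Bockstein is $\alpha_i \in \pi_{2m-1}\bS$ \cite{Rav}.

Suppose that $\alpha_i$ maps to zero in $\pi_*\cK(R)$.  Then the image of $a_i$ in $\pi_{2m}(\cK(R)/p)$ is the reduction of a class $z \in \pi_{2m}\cK(R)$.  The element $\theta(z) \in \pi_{2m}E$ is fixed by $\SL$, and it is nonzero because it is congruent to $v_1^i = u_1^i u^m$ modulo $p$.  This contradicts Lemma \ref{lem:weights}.

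When $p$ is odd, the $p$-primary image of $J$ is concentrated in the degrees $2i(p-1) - 1$.  In each of these degrees it is cyclic, and $\alpha_i$ generates its subgroup of order $p$.  It therefore maps injectively.  Finally, $\alpha_1$ acts as zero on the homotopy groups of any module over a complex orientable ring spectrum, which gives the last assertion.
\end{proof}

To study Galois extensions, we look at idempotents.  For a commutative ring spectrum $B$, let $X(B)$ be the profinite set of connected components of the prime spectrum of $\pi_0 L_{K(h)}(E \sma B)$.  The group $G$ acts on $X(B)$ through its action on $E$.

\begin{lemma}\label{lem:fixed}
If there is a multiplicative map $B \arr L_{K(h)}(\bS_{W(\bF_q)} \sma K(R))$, then $\SL$ fixes a point of $X(B)$.
\end{lemma}
\begin{proof}
The product of $\theta$ and the $G$-invariant map $\bS_{W(\bF_q)} \arr E$ gives a multiplicative map $f \colon B \arr E$ with $g \circ f \simeq f$ for all $g \in \SL$.  Its $E$-linear extension induces an $\SL$-equivariant ring homomorphism $\pi_0 L_{K(h)}(E \sma B) \arr A$.  Since $A$ is local, this homomorphism singles out one component, which is then fixed.
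\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
Assume (i).  By \cite{DH}, the ring $\pi_0 L_{K(h)}(E_h \sma E_h^{hH})$ consists of the continuous functions from $\bG_h/H$ to $\pi_0 E_h$.  Thus there is a $G$-equivariant map $X(E_h^{hH}) \arr \bG_h/H$.  By Lemma \ref{lem:fixed}, the group $\SL$ lies in a conjugate of $H$.  It is normal in $\bG_h$, so it lies in $H$.

For the converse, it suffices to treat $H = \SL$.  The $p^\infty$-cyclotomic extension of $L_{K(h)}\bS$ is the homotopy fixed point spectrum of $E_h$ for the kernel of a character $\bG_h \arr \bZ_p^\times$ that extends the reduced norm \cite{Wes, CSY}.  This character and the projection to the Galois group identify $\bG_h/\SL$ with $\bZ_p^\times \times \Gal(\bF_q/\bF_p)$.  Hence $E_h^{h\SL}$ is the $K(h)$-local smash product of $\bS_{W(\bF_q)}$ with the cyclotomic extension.  Now let $R$ be the $p^\infty$-cyclotomic extension of $L_{K(n)}\bS$.  Then $\cK(R) \neq 0$ by \cite{BSY}.  The cyclotomic redshift theorem \cite{BCSY} identifies $\cK(R)$ with the $p^\infty$-cyclotomic extension of $\cK(L_{K(n)}\bS)$, so it receives a multiplicative map from the cyclotomic extension of $L_{K(h)}\bS$.  This proves (i).
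\end{proof}

\begin{corollary}\label{cor:tmf}
Let $R$ be a commutative ring spectrum.  If there is a multiplicative map $\tmf \arr L_{K(2)}K(R)$, then $L_{K(2)}K(R) = 0$.
\end{corollary}
\begin{proof}
Take $h = 2$.  By the description of $L_{K(2)}\tmf$ in \cite{Beh}, the set $X(\tmf)$ consists of the isomorphism classes of supersingular elliptic curves over $k$ equipped with an isomorphism of their formal group with $\bH$.  The stabilizer in $G$ of such a point is the automorphism group of the curve, which is finite.  Since $\SL$ is infinite, the claim follows from Lemma \ref{lem:fixed}.
\end{proof}

We finish with the periodic families promised in the introduction.  Let $V$ be a generalized Moore spectrum of type $n$, with bottom cell in dimension zero and $BP_*V = BP_*/(p^{i_0}, \dotsc, v_{n-1}^{i_{n-1}})$.  Let $w \colon \Sigma^d V \arr V$ induce multiplication by a positive power of $v_n$, and let $v$ be a self-map of the cofiber $V/w$ that induces multiplication by a positive power of $v_h$.  For $i \geq 1$, restrict $v^i$ to the bottom cell and compose with the boundary map $V/w \arr \Sigma^{d+1}V$.  This defines a class $b_i \in \pi_*V$.  For example, when $h = 2$, $p \geq 5$ and $V = \bS/p$, the maps $w$ and $v$ can be chosen so that the $b_i$ project to the elements $\beta_i$ on the top cell.

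\begin{proposition}\label{prop:families}
Every class $b_i$ has nonzero image in $\pi_*(V \sma \cK(R))$.
\end{proposition}
\begin{proof}
Otherwise the image of $v^i$ in $\pi_*(V/w \sma \cK(R))$ lifts to $\pi_{2m}(V \sma \cK(R))$, where $2m > 0$ is the degree of $v^i$.  Apply $\theta$ and reduce modulo $I_n$.  We obtain an $\SL$-invariant element $z \in u^m k[[u_n]]$ that is congruent to $u^m$ modulo $u_n$.  Since $v_n$ is invariant modulo $I_n$, the element
\[
f = v_n^m / z^{p^n - 1} \in k[[u_n]]
\]
is invariant.  It has valuation $m > 0$, so $k((u_n))$ is a finite extension of $k((f))$.  Thus $\SL$ acts on $k[[u_n]]$ through a finite group.

An element of $G$ that acts trivially on $k[[u_n]]$ lifts to an automorphism of the restriction $\mathcal{F}$ of the universal deformation to $k[[u_n]]$.  The special fiber of $\mathcal{F}$ has height $h$ and its generic fiber has height $n$, so $\End(\mathcal{F}) \otimes \bQ$ embeds in both $D$ and $D'$.  It is therefore a division algebra over $\bQ_p$ whose dimension divides both $h^2$ and $n^2$, and so it equals $\bQ_p$.  Hence the kernel of the action of $\SL$ lies in the finite group $\SL \cap \bZ_p^\times$.  This would make $\SL$ finite, which is false.
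\end{proof}

\begin{remark}
The results pass to any object whose $K$-theory maps multiplicatively to $K(R)$.  In particular, the conclusions of Theorems \ref{thm:main} and \ref{thm:invariance} hold for the $K$-theory of perfect complexes on a nonconnective spectral scheme or stack that receives a map from the spectrum of a commutative ring spectrum $R$ with $L_{K(n)}R \neq 0$.

They also constrain associative ring spectra that have a representation of finite rank.  Suppose that $p$ is odd and that $B$ is a ring spectrum with a ring map to a matrix algebra $M_d(R)$, where $d \geq 1$.  The induced map $\cK(B) \arr \cK(R)$ sends the class of $B$ to $d$, and $d$ does not annihilate the $p$-primary image of $J$.  By Theorem \ref{thm:main}, the spectrum $\cK(B)$ is not a module over any complex orientable ring spectrum.
\end{remark}


\end{document}
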